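\documentclass[11pt,letterpaper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algpseudocode}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\polylog}{\operatorname{polylog}}
\newcommand{\new}{\mathrm{new}}
\newcommand{\out}{\mathrm{out}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{task}[theorem]{Task}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{A Faster Deterministic Linear Program Solver\\
and a Randomized Solver in $\tilde O(nd+d^\omega)$ Time}
\author{Claude}
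\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider a linear program $\min_{Ax=b,x\ge0}c^\top x$ with $n$ variables and $d$
constraints, to be solved to relative accuracy $\delta$. Van den Brand [SODA'20] solved it
deterministically in $O(n^\omega\log^2(n)\log(n/\delta))$ time for the known bounds on the
matrix exponent $\omega$, and asked what can be gained when $d\ll n$. For dense programs the
best answer so far is the randomized $\tilde O(nd+d^{2.5})$ bound of van den Brand et
al.~[STOC'21]. We improve both results. We give a deterministic algorithm with running time
$O((n^2d^{\omega-2}+n^2\log^2n)\log(n/\delta))$ and a zero-error randomized algorithm with
expected running time $\tilde O((nd+d^\omega)\log(n/\delta))$. Both bounds hold for every
value of $\omega$. Up to logarithmic factors, the second one is the cost of reading a dense
input and inverting a single $d\times d$ matrix.

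Neither algorithm maintains a matrix inverse. Our main tool is a procedure that shrinks the
duality gap by a constant factor, and stays in a wide neighborhood of the central path, while
using one \emph{fixed} projection matrix. It is a multiplicative weights method whose weights
have to be refreshed only $\tilde O(n)$ times in total. A refresh costs $O(n)$ time if the
projection is written down, and $\tilde O(d)$ amortized time if it is represented by a sketch.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

The fastest solvers for linear programs $\min_{Ax=b,x\ge0}c^\top x$ with
$A\in\R^{d\times n}$ share a design that goes back to Karmarkar \cite{Kar84} and Vaidya
\cite{Vai89}. They follow the central path in many short steps, and they update the inverse
of a slowly changing matrix along the way.

For $d=\Theta(n)$, Cohen, Lee and Song \cite{CLS19} obtained the running time
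$(n^\omega+n^{2.5-\alpha/2}+n^{2+1/6})n^{o(1)}$ in this way,\footnote{In this discussion we
omit factors polylogarithmic in $1/\delta$. Here $\omega$ and $\alpha$ are the matrix exponent
and its dual. It is now known that $\omega\le9/4$ \cite{Ope26} and $\alpha\ge1/2$
\cite{Uzn26}. The recent strongly polynomial algorithms (see \cite{LTF26}) have no dependence
on $\delta$, but their exponents are much larger.}
and van den Brand \cite{Bra20} matched it with a deterministic algorithm. Jiang, Song,
Weinstein and Zhang \cite{JSWZ21} lowered $1/6$ to $1/18$ using randomization, and Song
\cite{Son26} has recently given a solver that runs in matrix multiplication time. These
bounds do not decrease when $d$ is smaller than $n$. For that case there are randomized
algorithms with running times $\tilde O(\sqrt d\,(\mathrm{nnz}(A)+d^2))$ \cite{LS14,LS15},
$\tilde O(nd+d^3)$ \cite{BLSS20} and $\tilde O(nd+d^{2.5})$ \cite{BLL21}. They take about
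$\sqrt d$ steps and spend at least $d^2$ time on each, so none of them goes below $d^{2.5}$.
For example, at $d=n^{0.9}$ both lines of work give $n^{2.25+o(1)}$, which is no faster than
for $d=n$. A least squares problem of the same shape takes only $\tilde O(nd+d^\omega)$
time \cite{NN13}. This leads to the following version of an open problem from \cite{Bra20}:
\emph{Can the $n^\omega$ bound be improved as soon as $d$ is polynomially smaller than $n$,
and can dense linear programs of every shape be solved as fast as least squares?}

We show that the first is possible deterministically, and the second with randomization.

\begin{theorem}\label{thm:det}
Suppose that $A\in\R^{d\times n}$ has rank $d$, that $\min_{Ax=b,x\ge0}c^\top x$ is feasible
with optimal value $\mathrm{OPT}$, and that we are given $R>0$ such that every feasible point
has $\ell_1$-norm at most $R$. Given $0<\delta\le1$, a deterministic algorithm finds
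$x\ge0$ with
\begin{equation}\label{eq:guarantee}
c^\top x\le\mathrm{OPT}+\delta\|c\|_\infty R
\qquad\text{and}\qquad
\|Ax-b\|_1\le\delta\Big(R\sum_{i,j}|A_{i,j}|+\|b\|_1\Big)
\end{equation}
in time $O\big((n^2d^{\omega-2}+n^2\log^2n)\log(n/\delta)\big)$.
\end{theorem}

\begin{theorem}\label{thm:rand}
Under the same assumptions, a randomized algorithm finds $x\ge0$ satisfying
\eqref{eq:guarantee} in expected time $\tilde O\big((nd+d^\omega)\log(n/\delta)\big)$.
Its output is always correct.
\end{theorem}

The assumptions and the guarantee \eqref{eq:guarantee} are those of
\cite[Theorem~1.1]{Bra20}. As in that paper, time is the number of arithmetic operations.

\begin{remark}
The term $n^2d^{\omega-2}$ is the cost of forming one $n\times n$ projection matrix of rank
$d$. It can be replaced by $nd^{\omega-1}$ plus the time to multiply an $n\times d$ by a
$d\times n$ matrix. For $d=n^\beta$ with $1/2\le\beta\le1$, this is
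$n^{1+\beta+1/(4\beta)+o(1)}$ by \cite[Corollary~1.2]{Uzn26}. With $\omega\le9/4$ we get the
following exponents of $n$, rounded up.
\begin{center}
\begin{tabular}{llcccc}
 & & $d=n^{2/3}$ & $d=n^{0.8}$ & $d=n^{0.9}$ & $d=\Theta(n)$\\ \hline
\cite{Bra20} & deterministic & 2.25 & 2.25 & 2.25 & 2.25\\
Theorem~\ref{thm:det} & deterministic & 2.042 & 2.113 & 2.178 & 2.25\\ \hline
\cite{BLL21} & randomized & 1.667 & 2 & 2.25 & 2.5\\
Theorem~\ref{thm:rand} & randomized & 1.667 & 1.8 & 2.025 & 2.25
\end{tabular}
\end{center}
Theorem~\ref{thm:rand} is polynomially faster than all the earlier bounds above for every
$2/3<\beta<1$. For $0.87\le\beta<1$ this is true even of the deterministic algorithm. Nearly
linear time on dense inputs is now reached at $n\ge d^{\omega-1}$ instead of $n\ge d^{1.5}$.
\end{remark}

For $d=\Theta(n)$ and $\omega>2$, Theorem~\ref{thm:det} gives $O(n^\omega\log(n/\delta))$.
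This saves a factor $\log^2n$ over \cite{Bra20} and has no terms $n^{2.5-\alpha/2}$ or
$n^{2+1/6}$. In view of \cite{Son26} we claim no priority for the removal of these two
terms.\footnote{We know \cite{Son26} only from its citation in \cite{SZ26}, which lists it
among the matrix multiplication time solvers for $n$ variables and $O(n)$ constraints.}

\paragraph{Technical Ideas}
A short step method needs about $\sqrt n$ different projections to halve the duality gap.
We use only the first of them. In the scaling of the current point, the next point that we
want has $\ell_1$-norm $O(n)$, and an $\ell_\infty$-error of a small constant can be repaired.
Finding it is thus similar to solving a matrix game to accuracy $1/n$, for a matrix of
spectral norm one. We use multiplicative weights with a correction term. The correction
makes the potential pay for the squared $\ell_2$-norm of the current residual. This bounds
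both the number of iterations and the total movement of the weights by $\tilde O(n)$. We then
have to pay only for the weights that moved.

The ingredients have the following sources. Alternating between a first-order method on a
fixed projection and a rescaling is the scheme of Chubanov \cite{Chu15}, and Hoberg and
Rothvoss \cite{HR17} use multiplicative weights in a related scheme. These methods rescale
polynomially many times. We rescale $O(\log(n/\delta))$ times, because we stay in the wide
neighborhood of the central path \cite{MTY93}. Our exponential potential is modeled on the
one of Grigoriadis and Khachiyan \cite{GK95}. That quadratic time might suffice is suggested by
the coordinate methods of Carmon, Jin, Sidford and Tian \cite{CJST20}, whose cost depends on
the $\ell_2$-norms of the rows and columns of the game matrix. The correction term is an
extragradient step \cite{Kor76} along a Douglas--Rachford type residual \cite{LM79}, and as in
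\cite{HIMM20} it is much longer than the update step. Maintaining the product of a matrix
with a lazily updated vector is the idea of \cite{Bra20}. The sketching data-structures of
Section~\ref{sec:ds} adapt those of \cite{BLSS20,BLN20}. Our contribution is the long step of
Section~\ref{sec:path} and its analysis.

\section{Outline}

This section gives the intuition. The proofs do not depend on it.

\subsection{Long Step Central Path Method (Details in Section~\ref{sec:alg})}

We keep a primal solution $x$ and a dual slack $s$ with $x_is_i\ge\mu$ for all $i$ and duality
gap $\ip xs=O(n\mu)$. A long step replaces $\mu$ by $\mu/4$. After a diagonal scaling, $x$ and
$s$ are the same vector $p$, and the linear constraints read $x\in p+V^\perp$ and $s\in p+V$
for a $d$-dimensional subspace $V$. We choose the scale so that $\mu=\kappa^2$ for a
polylogarithmic $\kappa$. Then $p\ge\kappa$, so an error of $O(\log n)$ per entry disappears
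when we mix a small multiple of $p$ into the solution.

\subsection{Lazy Multiplicative Weights (Details in Sections~\ref{sec:change} and~\ref{sec:centered})}

Each iteration produces a pair $(x,s)$ that may have negative entries, and the output is
essentially the average of these pairs. We keep weights $u,v>0$. The weight $u_i$ grows when
$s_i<\kappa^2/(1+u_i)$, and $v_i$ grows when $x_i<u_i/2$. If the weights stay polynomially
bounded, then both lower bounds nearly hold on average. By Cauchy--Schwarz, the product of the
averages of $x_i$ and $s_i$ is then $\Omega(\kappa^2)$ after mixing in $p$.

The weights also serve as guesses for $x$ and $s$. Let $r$ be the residual of these guesses in
the linear constraints. We obtain $(x,s)$ by correcting the guesses along $r$. The sum of the
weights then changes at a rate of at most
\[
O(n\kappa^2)-\text{(duality gap)}-\Omega(\|r\|_2^2).
\]
So on average both the gap and $\|r\|_2^2$ are $O(n\kappa^2)$. The last term has a second use.
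It absorbs the error of replacing a weight $w_i$ by an outdated copy that is off by
$\sqrt{1+w_i}$. The residual forces refreshes of these copies at a rate of about
$\sum_i\sqrt{1+w_i}\,|r_i|\le\sqrt{n+\|w\|_1}\,\|r\|_2=\tilde O(n)$. A refresh reads one column
of the projection onto $V$, and Theorem~\ref{thm:det} follows.

\subsection{Avoiding the Projection Matrix (Details in Sections~\ref{sec:ds} and~\ref{sec:time})}

In time $\tilde O(nd+d^\omega)$ we cannot form the projection. A sparse subspace embedding
gives us instead a matrix $C$ with range $V$, stored as a product of an $n\times d$ and a
$d\times\tilde O(d)$ matrix. We write dual slacks as $p+Cz$ and let further weights control
$z$. The correction along $r$ would now need dense matrix-vector products, so we replace $r$ by
a sample of $\tilde O(1)$ entries on average. The terms of the analysis that are quadratic in
the sample cancel exactly (Lemma~\ref{lem:identity}). The remaining noise is a martingale and
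causes only $\tilde O(n)$ further refreshes. Finally, every vector that we need is the product
of a rarely changing matrix and a known vector of dimension $O(d)$. Sketches therefore find each
sample and each refresh in $\tilde O(d)$ amortized time.

\section{Preliminaries}

\paragraph{Notation}
Products, quotients, inequalities and functions such as $\exp$ and $|\cdot|$ act entry by
entry on vectors. A scalar in place of a vector stands for the constant vector. We write
$\ip ab$ for the inner product, $(a,b)$ for concatenation, $H_i$ for the $i$th row of a matrix
$H$, and $\|H\|_2$ for its spectral norm. We assume $n\ge2$. Outside of Section~\ref{sec:ds},
$\tilde O$ hides factors $\polylog(n)$. We often use $e^y\le1+y+y^2$ for $|y|\le1$.

\paragraph{Model and Fast Matrix Multiplication}
Arithmetic on real numbers is exact and has unit cost. This includes square roots, $\exp$ and
$\ln$ and, for Theorem~\ref{thm:rand}, drawing a uniform number from $[0,1]$. In our bounds,
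$\omega\ge2$ is any constant such that $d\times d$ matrices can be multiplied and inverted in
$O(d^\omega)$ time. For $M\in\R^{n\times d}$ of rank $d$, the projection
$M(M^\top M)^{-1}M^\top$ can then be computed in $O(n^2d^{\omega-2})$ time by cutting $M$ into
$d\times d$ blocks.

\paragraph{Sketching}
Theorem~\ref{thm:rand} uses two known results.

\begin{lemma}[Johnson--Lindenstrauss \cite{Ach03}]\label{lem:jl}
Let $0<\varepsilon,\varepsilon'<1/2$. There is
$k=O(\varepsilon^{-2}\log(1/\varepsilon'))$ such that a $k\times m$ matrix $\Pi$ with
independent uniform entries $\pm1/\sqrt k$ satisfies, for each fixed $a\in\R^m$,
$(1-\varepsilon)\|a\|_2^2\le\|\Pi a\|_2^2\le(1+\varepsilon)\|a\|_2^2$ with probability at least
$1-\varepsilon'$.
\end{lemma}

\begin{lemma}[Sparse subspace embedding \cite{NN13}]\label{lem:ose}
For $d\le n$ there are $N=\tilde O(d)$, $k=\tilde O(1)$ and a random matrix
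$S_0\in\R^{N\times n}$, which can be generated in $\tilde O(n)$ time, with the following
properties. Each column has $k$ non-zero entries, all equal to $\pm1/\sqrt k$. For each fixed
$d$-dimensional subspace $V\subseteq\R^n$, with probability at least $0.9$ we have
$\|S_0a\|_2\ge\|a\|_2/2$ for all $a\in V$.
\end{lemma}

\section{Vector Maintenance}\label{sec:ds}

This section provides two data-structures for vectors of the form $Hy$, where
$H\in\R^{m\times D}$ rarely changes and $y$ is arbitrary. They are needed only for
Theorem~\ref{thm:rand}. Sampling through sketches and detecting changes over dyadic time
windows are techniques of \cite{BLSS20,BLN20}. We give full proofs because we need a bound
that charges drift in $\ell_1$ and noise in squared $\ell_2$.

The inputs to the data-structures will depend on their earlier answers. We therefore state the
guarantees for idealized versions. An idealized data-structure is \emph{realizable} if, for any
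given $K$ and $0<\varepsilon<1/2$, there is an actual data-structure that gives the same
answers in the same time throughout $K$ adaptively chosen operations, with probability at least
$1-\varepsilon$. In this section $\tilde O$ hides factors $\polylog(mK/\varepsilon)$.

\begin{lemma}\label{lem:sampler}
There is a realizable data-structure with the following operations.
\begin{itemize}
\item \textsc{Initialize}$(H)$ stores $H\in\R^{m\times D}$ in $\tilde O(mD)$ time.
\item \textsc{Update}$(i,h)$ replaces row $i$ of $H$ by $h$ in $\tilde O(D)$ time.
\item \textsc{Sample}$(y)$ returns a set that, conditioned on the past, contains each $i$
independently with probability $\min\{1,(Hy)_i^2\}$. The expected time is
$\tilde O\big(D+D\sum_i\min\{1,(Hy)_i^2\}\big)$.
\end{itemize}
\end{lemma}

The second data-structure keeps a lazy copy $\tilde\ell$ of a vector $\ell$. To
\emph{refresh} entry $i$ means to set $\tilde\ell_i\leftarrow\ell_i$. The accuracy that we need
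is
\begin{equation}\label{eq:lazy}
\theta\,|\ell-\tilde\ell|\le\tfrac12,
\qquad\text{where }\theta:=\sqrt{1+\exp(\tilde\ell)}.
\end{equation}

\begin{lemma}\label{lem:tracker}
Let $\ell^{(k)}=H^{(k)}y^{(k)}$ for $k=0,\dots,\tau$ be a random sequence, where
$H^{(k)}\in\R^{m\times D}$, $\ell^{(0)}=0$, and $\tau\le T$ is a stopping time. We are given
$T$, $H^{(0)}$ and $y^{(0)}$. At time $k\ge1$ we receive $y^{(k)}$ and the rows in which
$H^{(k)}$ differs from $H^{(k-1)}$. There is a realizable data-structure (with $K=T$) that
starts with $\tilde\ell^{(0)}=0$ and at each time refreshes and reports some entries, so that
\eqref{eq:lazy} holds afterwards. The refreshes depend only on $\ell^{(0)},\dots,\ell^{(k)}$.

Suppose that $\ell^{(k+1)}-\ell^{(k)}=\alpha^{(k)}+\beta^{(k)}$, where $\beta^{(k)}$ has mean
zero conditioned on everything up to time $k$, and that
\[
\E\sum_{k<\tau}\big(\|\theta^{(k)}\alpha^{(k)}\|_1+\|\theta^{(k)}\beta^{(k)}\|_2^2\big)
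\le\Lambda .
\]
Then the expected number of refreshes is $\tilde O(\Lambda)$. The expected total time is
$\tilde O(D(m+T+\Lambda+U))$, where $U$ is the expected number of rows received.
\end{lemma}

We describe both constructions in Section~\ref{sec:ds:outline}, verify their answers in
Section~\ref{sec:ds:correct}, and bound their cost in Section~\ref{sec:ds:time}.

\subsection{Outline of the Data-Structures}\label{sec:ds:outline}

\paragraph{Sampling}
Pad $H$ with zero rows so that $m=2^L$ with $L\ge1$. Build a complete binary tree on the rows,
and identify a node with the set $J$ of rows below it. Draw $\Pi$ from Lemma~\ref{lem:jl} with
accuracy $1/(10L)$ and failure probability $\varepsilon/(2mK)$. Node $J$ stores the matrix
$\Pi H_J$, where $H_J$ is $H$ with all rows outside $J$ set to zero.

For a query $y$ write $a=Hy$, $a_J=H_Jy$ and $\nu(J)=\|\Pi H_Jy\|_2^2$. Each $a_i$ and each
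$\nu(J)$ can be evaluated in $\tilde O(D)$ time. Starting at the root, we \emph{expand} every
inner node with $\nu(J)\ge1/4$, which means that we visit both of its children. The nodes that
are visited but not expanded partition the rows. We treat each such node $J$ independently.
\begin{itemize}
\item If $J=\{i\}$ is a leaf, we return $i$ with probability $\min\{1,a_i^2\}$.
\item If $J$ is an inner node with $\nu(J)>0$, we start a Poisson distributed number of
independent walks at $J$, with mean $2$. A walk moves to a child with probability proportional
to $\nu$, until it reaches a leaf $i$. Let $\rho_i$ be the product of the transition
probabilities on its way. We accept the walk with probability $-\ln(1-a_i^2)/(2\rho_i)$. We
return all leaves at which some walk was accepted.
\end{itemize}
Call the query \emph{good} if $\nu(J)$ is within a factor $1\pm1/(10L)$ of $\|a_J\|_2^2$ for
all nodes $J$. The idealized version runs the above procedure on good queries. On all other
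queries it returns a set with the correct distribution at no cost.

\paragraph{Maintaining the lazy copy}
Let $\psi^{(k)}=\sum_{k'<k}\theta^{(k')}(\ell^{(k'+1)}-\ell^{(k')})$ and
$L'=\lfloor\log_2T\rfloor+1$. At time $k\ge1$ we refresh exactly those $i$ for which
\begin{equation}\label{eq:rule}
|\psi^{(k)}_i-\psi_i^{(k-2^j)}|\ge\frac1{4L'}
\qquad\text{for some $j$ such that $2^j$ divides $k$.}
\end{equation}
Let $k_0$ be the last time before $k$ at which $i$ was refreshed, or $0$ if there is none.
Since $\theta_i$ changes only at refreshes of $i$,
\begin{equation}\label{eq:psi}
\psi_i^{(k)}=\psi_i^{(k_0)}+\theta_i^{(k_0)}\big(\ell_i^{(k)}-\ell_i^{(k_0)}\big).
\end{equation}
Hence $\psi^{(k)}=\bar H^{(k)}(y^{(k)},1)$, where row $i$ of $\bar H^{(k)}$ is
$\big(\theta_i^{(k_0)}H_i^{(k)},\ \psi_i^{(k_0)}-\theta_i^{(k_0)}\ell_i^{(k_0)}\big)$.
This row changes only when $H_i$ changes or after $i$ is refreshed.

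For each $0\le j<L'$ we keep one instance of Lemma~\ref{lem:sampler}. Whenever $2^j$ divides
$k$, we update its matrix to $[\bar H^{(k)},-\bar H^{(k-2^j)}]$ and call \textsc{Sample} on
$4L'(y^{(k)},1,y^{(k-2^j)},1)$. For each returned index we test the inequality in
\eqref{eq:rule} exactly, in $O(D)$ time.

\subsection{Correctness}\label{sec:ds:correct}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}, answers and realizability]
Consider a good query and an inner node $J$ with $0<\nu(J)<1/4$. Then $\|a_J\|_2^2\le1/2$.
Each transition probability is at least $1-1/(5L)$ times the one defined by the exact squared
norms. Therefore $\rho_i\ge\frac45a_i^2/\|a_J\|_2^2\ge a_i^2$ for all $i\in J$. Also
$-\ln(1-a_i^2)\le2a_i^2$, so the acceptance probability is at most one. By Poisson thinning,
the numbers of accepted walks at the leaves $i\in J$ are independent Poisson variables with
means $-\ln(1-a_i^2)$. Thus each $i\in J$ is returned independently with probability $a_i^2$.
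If $\nu(J)=0$, then $a_J=0$ and it is correct to return nothing from $J$.

So in the idealized version, conditioned on $\Pi$ and on the past, every answer has the
claimed distribution. That distribution does not depend on $\Pi$. It follows that the whole
sequence of operations and answers is independent of $\Pi$. By a union bound over at most $K$
queries and $2m$ nodes, all queries are good with probability at least $1-\varepsilon$. In that
event the actual and the idealized version behave identically.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tracker}, answers and realizability]
An index satisfying \eqref{eq:rule} is returned by the corresponding instance with probability
one, so we refresh exactly these indices. An entry that is refreshed at time $k$ satisfies
\eqref{eq:lazy}. For any other entry $i$, split $[k_0,k]$ into at most $2L'$ intervals
$[k'-2^j,k']$ with $2^j$ dividing $k'$. Entry $i$ was not refreshed at any of the right
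endpoints $k'$. Hence $|\psi_i^{(k)}-\psi_i^{(k_0)}|\le2L'/(4L')=1/2$, which is
\eqref{eq:lazy} by \eqref{eq:psi}. Realizability follows from that of the $L'$ instances, each
used with failure probability $\varepsilon/L'$ for $O(mT)$ operations.
\end{proof}

\subsection{Complexity}\label{sec:ds:time}

\begin{proof}[Proof of Lemma~\ref{lem:sampler}, running time]
Each node stores $\tilde O(D)$ numbers, and the matrix of an inner node is the sum of those of
its children. An update affects $L+1$ nodes. This gives the first two bounds. In a good query,
an expanded node has $\|a_J\|_2^2\ge1/5$ and hence $\sum_{i\in J}\min\{1,a_i^2\}\ge1/5$. Nodes
of equal depth are disjoint, so at most $5L\sum_i\min\{1,a_i^2\}$ nodes are expanded. Each
visited node costs $\tilde O(D)$ expected time, including its walks.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tracker}, running time]
Set $\alpha^{(k)}=\beta^{(k)}=0$ for $k\ge\tau$, and fix $j$. Over a window $I$ of $2^j$
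steps, $\psi_i$ changes by $a_{I,i}+b_{I,i}$, where
$a_{I,i}=\sum_{k\in I}\theta_i^{(k)}\alpha_i^{(k)}$ and
$b_{I,i}=\sum_{k\in I}\theta_i^{(k)}\beta_i^{(k)}$. The terms of $b_{I,i}$ are martingale
differences, so $\E\, b_{I,i}^2=\sum_{k\in I}\E(\theta_i^{(k)}\beta_i^{(k)})^2$. All reals
$a,b$ satisfy $\min\{1,(a+b)^2\}\le2|a|+2b^2$, as one sees by distinguishing whether
$|a|\ge1/2$. The windows of instance $j$ are disjoint, and thus
\[
\E\sum_I\sum_i\min\big\{1,(4L')^2(a_{I,i}+b_{I,i})^2\big\}\le2(4L')^2\Lambda .
\]
Summing over $j$, the expected number of returned indices is $\tilde O(\Lambda)$. This also
bounds the number of refreshes. The calls to \textsc{Sample} take $\tilde O(D(T+\Lambda))$
expected time. Each change to a row of $\bar H$ causes at most two calls to \textsc{Update} per
instance, one for each half of its matrix. These cost $\tilde O(D(U+\Lambda))$ in expectation,
and the initialization costs $\tilde O(mD)$.
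\end{proof}

\section{Central Path Method}\label{sec:path}

We now present the long step and prove both theorems.

\begin{definition}
A pair $x,s\in\R^n$ is \emph{feasible} if $x,s\ge0$, $Ax=b$, and $s=c-A^\top y$ for some $y$.
For $\mu>0$, a feasible pair is \emph{$\mu$-centered} if $xs\ge\mu$ and $\ip xs\le400n\mu$.
\end{definition}

\begin{lemma}\label{lem:longstep}
Given a $\mu$-centered pair, we can compute a $(\mu/4)$-centered pair
\begin{enumerate}
\item[(a)] deterministically in time $O(n^2d^{\omega-2}+n^2\log^2n)$, or
\item[(b)] by a zero-error randomized algorithm in expected time $\tilde O(nd+d^\omega)$.
\end{enumerate}
\end{lemma}

Both parts use the algorithm of Section~\ref{sec:alg}. Section~\ref{sec:change} bounds how far
its weights move in one iteration. Section~\ref{sec:centered} shows that its output is
centered. Section~\ref{sec:time} gives the two implementations and finishes the proofs. We make
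no attempt to optimize constants.

\subsection{The Long Step}\label{sec:alg}

Let $(x^0,s^0)$ be the given $\mu$-centered pair. For a parameter $\kappa$ fixed below, put
\[
W=\diag\big(\sqrt{x^0/s^0}\big),\qquad M=WA^\top,\qquad
p=\kappa\sqrt{x^0s^0/\mu},\qquad B=n\kappa^2,
\]
and let $V$ be the range of $M$. The map
$(x,s)\mapsto\frac{\kappa}{\sqrt\mu}(W^{-1}x,Ws)$ sends $(x^0,s^0)$ to $(p,p)$ and multiplies
all products $x_is_i$ by $\kappa^2/\mu$. It turns the linear constraints on $x$ and $s$ into
$x\in p+V^\perp$ and $s\in p+V$. Hence Lemma~\ref{lem:longstep} asks us to solve the following
task.

\begin{task}\label{task}
Given $p\ge\kappa$ with $\|p\|_2^2\le400B$, find positive vectors $x\in p+V^\perp$ and
$s\in p+V$ with $xs\ge\kappa^2/4$ and $\ip xs\le100B$.
\end{task}

Define the affine function $G(x,s)=\ip p{x+s}-\|p\|_2^2$. For all $x,s\in\R^n$ we have
\begin{equation}\label{eq:gap}
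\ip xs=G(x,s)+\ip{x-p}{s-p}.
\end{equation}
In particular, $G(x,s)=\ip xs$ when the linear constraints hold. The algorithm accesses $V$
only through the following object.

\begin{definition}\label{def:rep}
Let $\sigma\ge1$. A \emph{$\sigma$-representation} of $V$ consists of matrices
$C\in\R^{n\times N}$ and $S\in\R^{N\times n}$ with $N\le n$ such that the columns of $C$ lie in
$V$, $CSa=a$ for all $a\in V$, $\|C\|_2\le1$, and every column of $S$ has $\ell_1$-norm at most
$\sigma$.
\end{definition}

For example, the orthogonal projection $C=P$ onto $V$ and $S=I$ form a $1$-representation.

\paragraph{Parameters}
Let $t=10^{-6}$ and $\lambda=10^{-9}$. Let $\kappa\ge2$ be the smallest power of two with
\begin{equation}\label{eq:kappa}
\lambda\kappa\ge3\sigma\ln(2n\kappa^2)=3\sigma\ln(2B).
\end{equation}
Then $\kappa\ge10^9$ and $\kappa=O(\sigma\log(\sigma n))$. Note that $V$ does not depend on
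$\kappa$. We perform $T=\lceil B/1000\rceil$ iterations with step size
$\eta=t/T\le1/(1000B)$.

The state of Algorithm~\ref{alg} is a vector $\ell=(\ell^u,\ell^v,\ell^+,\ell^-)$ with blocks
of dimensions $n,n,N,N$. Its total dimension is $m\le4n\le tB$. The weights are
$w=\exp(\ell)$, but the algorithm only uses their lazy copies $\tilde w=\exp(\tilde\ell)$. A
superscript $(k)$ refers to iteration $k$.

\begin{algorithm}[ht]
\caption{The long step}\label{alg}
\begin{algorithmic}[1]
\Procedure{LongStep}{$p,C,S$}
\State $\ell\leftarrow0$, \quad $\tilde\ell\leftarrow0$
\For{$k=0,\dots,T-1$}
  \State $(u,v,z^+,z^-)\leftarrow\exp(\tilde\ell)$, \quad $z\leftarrow z^+-z^-$, \quad
         $f\leftarrow\kappa^2/(1+u)$
  \State $g\leftarrow p+Cz-v$, \quad $h\leftarrow C^\top(u-p)$ \Comment{The residual $r=(g,h)$}
  \State $(\hat g,\hat h)\leftarrow\textsc{Estimate}(g,h)$
  \State $x\leftarrow u-\hat g$, \quad $s\leftarrow p+C(z+\hat h)$, \quad
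         $q\leftarrow C^\top(x-p)$
  \State $\Delta\leftarrow(f-s,\ u/2-x,\ q,\ -q)$, \quad $\ell\leftarrow\ell+\eta\Delta$
  \State Refresh entries of $\tilde\ell$ so that \eqref{eq:lazy} holds.\label{line:refresh}
  \State \textbf{if} $\|\exp(\tilde\ell)\|_1>B$ \textbf{then abort}
\EndFor
\State $x^\out\leftarrow\big(\lambda p+\eta\sum_kx^{(k)}-S^\top\ell^+\big)/(t+\lambda)$
\State $s^\out\leftarrow\big(\lambda p+\eta\sum_ks^{(k)}\big)/(t+\lambda)$
\State \Return $(x^\out,s^\out)$
\EndProcedure
\end{algorithmic}
\end{algorithm}

Line~\ref{line:refresh} may use any rule that depends only on the values of $\ell$ so far. For
the estimate $\hat r=(\hat g,\hat h)$ of $r=(g,h)$ we consider two variants.
\begin{itemize}
\item In the \emph{exact variant}, $\hat r=r$. The algorithm is then deterministic.
\item In the \emph{sampled variant}, we select each index $i$ independently with probability
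$\pi_i=\min\{1,\eta r_i^2\}$. We set $\hat r_i=r_i/\pi_i$ if $i$ is selected and $|r_i|\ge1$,
and $\hat r_i=0$ otherwise.
\end{itemize}
The next two subsections apply to both variants.

\subsection{Bounding the change per iteration}\label{sec:change}

Fix an iteration, and let $\E_k$ denote the expectation conditioned on the state at its start.
Put
\[
\bar\Delta=\E_k\Delta,\qquad Q=\tfrac12\ip uv+\|r\|_2^2 .
\]
We show that $B$ and $Q$ control the size of the step.

\begin{lemma}\label{lem:change}
In every iteration the following hold.
\begin{enumerate}
\item[(i)] For each $i$, the noise $X_i=\eta(\Delta_i-\bar\Delta_i)$ satisfies
$\E_kX_i^2\le\eta$ and $\E_ke^{X_i}\le e^\eta$.
\item[(ii)] $\|\theta\bar\Delta\|_1\le28B+\frac38Q$.
\item[(iii)] $\eta\|\bar\Delta+1\|_\infty\le1$ and
$\eta\sum_iw_i(\bar\Delta_i+1)^2\le B+\frac18Q$.
\end{enumerate}
\end{lemma}

We first collect what \eqref{eq:lazy} gives at the start of an iteration. It implies
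$|\ell-\tilde\ell|\le1/2$, and so
$|w-\tilde w|\le2\tilde w|\ell-\tilde\ell|\le\tilde w/\theta\le\theta$. As the algorithm has
not aborted, and $\|\tilde w\|_1=m$ initially, we have
\begin{equation}\label{eq:basic}
\tilde w/2\le w\le2\tilde w,\qquad|w-\tilde w|\le\theta,\qquad
\|\tilde w\|_1\le B,\qquad\|\theta\|_2^2=m+\|\tilde w\|_1\le2B .
\end{equation}
The first inequality also holds when the algorithm stops. Next we examine the estimate.

\begin{lemma}\label{lem:estimate}
We have $\|\E_k\hat r\|_2\le\|r\|_2$ and $\ip r{\E_k\hat r}\ge\|r\|_2^2-2n$. For each fixed
vector $a$ with $\|a\|_2\le1$, the variable $X=\eta\ip a{\hat r-\E_k\hat r}$ satisfies
$\E_kX^2\le\eta$ and $\E_ke^X\le e^\eta$.
\end{lemma}

\begin{proof}
This is clear in the exact variant. In the sampled variant, $\E_k\hat r$ is $r$ with all entries
of absolute value less than one set to zero. Since $r$ has at most $2n$ entries, the first two
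claims follow.

The variable $X$ is the sum of the independent mean zero terms
$Y_i=\eta a_i(\hat r_i-\E_k\hat r_i)$. Such a term vanishes unless $|r_i|\ge1$ and
$\pi_i=\eta r_i^2<1$. In that case $\eta\hat r_i\in\{0,1/r_i\}$, so $|Y_i|\le1$ and
$\E_kY_i^2\le a_i^2\pi_i/r_i^2=\eta a_i^2$. Hence $\E_kX^2\le\eta$ and
$\E_ke^X\le\prod_i(1+\E_kY_i^2)\le e^\eta$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:change}]
By definition,
\begin{equation}\label{eq:xsq}
x=u-\hat g,\qquad s=v+g+C\hat h,\qquad q=h-C^\top\hat g .
\end{equation}
With $\Delta^0=(f-v,-u/2,0,0)$ this gives
\[
\Delta=\Delta^0+(-g,\,0,\,h,\,-h)+(-C\hat h,\ \hat g,\ -C^\top\hat g,\ C^\top\hat g).
\]
Only the last summand is random. Since $\|C\|_2\le1$, each of its entries has the form
$\ip a{\hat r}$ with $\|a\|_2\le1$. So (i) follows from Lemma~\ref{lem:estimate}. By the same
lemma, $\bar\Delta=\Delta^0+\Delta^1$ with
\[
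\|\Delta^1\|_2\le\sqrt2\,\|r\|_2+\sqrt3\,\|\E_k\hat r\|_2\le4\|r\|_2 .
\]

For (ii) we use $\sqrt{1+u}\,f\le\kappa^2$ and the inequality $\sqrt{1+y}\le3+y/8$ for
$y\ge0$. Together with $\|u\|_1+\|v\|_1\le B$ they give
\[
\|\theta\Delta^0\|_1\le\ip{\sqrt{1+u}}{f+v}+\tfrac12\ip{\sqrt{1+v}}u
\le B+3B+\tfrac3{16}\ip uv .
\]
By Cauchy--Schwarz and \eqref{eq:basic},
$\|\theta\Delta^1\|_1\le4\sqrt{2B}\,\|r\|_2\le24B+\frac13\|r\|_2^2$. The sum of the two bounds
is at most $28B+\frac38Q$.

For (iii) note that $\|r\|_2\le\|g\|_2+\|h\|_2\le2\|p\|_2+\|\tilde w\|_1\le40\sqrt B+B\le2B$
and $\|\Delta^0\|_\infty\le B$. Thus $\|\bar\Delta+1\|_\infty\le10B\le1/\eta$. Moreover,
$u_jf_j^2\le\kappa^4$ and $u_j+v_j\le B$ for all $j$, so
\[
\sum_i\tilde w_i(\Delta_i^0)^2\le\sum_j\big(u_jf_j^2+u_jv_j^2+v_ju_j^2\big)\le B^2+B\ip uv .
\]
Using $w\le2\tilde w$ and $(y_1+y_2+y_3)^2\le3(y_1^2+y_2^2+y_3^2)$, we obtain
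\[
\sum_iw_i(\bar\Delta_i+1)^2\le6\big(B^2+B\ip uv+16B\|r\|_2^2+B\big)\le12B^2+96BQ .
\]
Multiplying by $\eta\le1/(1000B)$ proves (iii).
\end{proof}

\subsection{Maintaining centrality}\label{sec:centered}

Let $\tau\le T$ be the number of iterations performed, including one that ends in an abort.
This subsection proves the following.

\begin{proposition}\label{prop:success}
With probability at least $0.65$, Algorithm~\ref{alg} does not abort and its output solves
Task~\ref{task}. In particular, the exact variant always succeeds. Furthermore,
\begin{equation}\label{eq:totals}
\E\sum_{k<\tau}\eta\|r^{(k)}\|_2^2\le\frac B{1000}
\qquad\text{and}\qquad
\E\sum_{k<\tau}\eta\|\theta^{(k)}\bar\Delta^{(k)}\|_1\le\frac B{1000}.
\end{equation}
\end{proposition}

Our potential is $\Phi=\|w\|_1$. The following identity describes its first-order change. It
holds for every value of $\hat r$.

\begin{lemma}\label{lem:identity}
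$\ip{\tilde w}\Delta=\ip uf-G(x,s)-\frac12\ip uv-\ip r{\hat r}$.
\end{lemma}

\begin{proof}
By definition,
$\ip{\tilde w}\Delta=\ip uf+\frac12\ip uv+\ip zq-\big(\ip us+\ip vx\big)$. Expanding shows that
\[
\ip us+\ip vx=\ip uv+\ip xs+\ip{u-x}{s-v}.
\]
By \eqref{eq:gap}, \eqref{eq:xsq} and $s-p=C(z+\hat h)$,
\begin{align*}
\ip xs&=G(x,s)+\ip q{z+\hat h}=G(x,s)+\ip qz+\ip h{\hat h}-\ip{\hat g}{C\hat h},\\
\ip{u-x}{s-v}&=\ip{\hat g}g+\ip{\hat g}{C\hat h}.
\end{align*}
When we substitute these, the terms $\ip{\hat g}{C\hat h}$ and $\ip qz$ cancel, and the claim
follows.
\end{proof}

\begin{lemma}\label{lem:potential}
Let $\Phi$ and $\Phi^\new$ be the potential before and after an iteration. Then
\[
\E_k\big[\Phi^\new+\eta G(x,s)\big]+\tfrac\eta2Q\le\Phi+33\eta B .
\]
\end{lemma}

\begin{proof}
By parts (i) and (iii) of Lemma~\ref{lem:change},
\[
\E_k\Phi^\new\le\sum_iw_ie^{\eta(\bar\Delta_i+1)}
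\le\Phi+\eta\Big(\Phi+\ip{\tilde w}{\bar\Delta}+\ip{w-\tilde w}{\bar\Delta}+B+\tfrac18Q\Big).
\]
We bound the first three terms in the parentheses. By \eqref{eq:basic}, $\Phi\le2B$. By
Lemmas~\ref{lem:identity} and~\ref{lem:estimate}, and since $\ip uf\le B$ and $2n\le B$,
\[
\ip{\tilde w}{\bar\Delta}\le2B-\E_kG(x,s)-Q .
\]
By \eqref{eq:basic} and Lemma~\ref{lem:change}(ii),
$\ip{w-\tilde w}{\bar\Delta}\le\|\theta\bar\Delta\|_1\le28B+\frac38Q$. In total the parentheses
are at most $33B-\E_kG(x,s)-\frac12Q$.
\end{proof}

For the rest of this subsection, $\ell$ and $\Phi$ denote the values after iteration
$\tau-1$. Let $\Gamma=\eta\sum_{k<\tau}G(x^{(k)},s^{(k)})$. Summing the updates gives
\begin{equation}\label{eq:sums}
\eta\sum_{k<\tau}s^{(k)}=\eta\sum_{k<\tau}f^{(k)}-\ell^u,\qquad
\eta\sum_{k<\tau}x^{(k)}=\frac\eta2\sum_{k<\tau}u^{(k)}-\ell^v .
\end{equation}
Individual values of $G$ can be negative, so we need a lower bound on $\Gamma$.

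\begin{lemma}\label{lem:lower}
We always have $\Gamma\ge-\Phi/2-401tB$.
\end{lemma}

\begin{proof}
Since $f$, $u$ and $p$ are positive, \eqref{eq:sums} gives
$\Gamma\ge-\ip p{\ell^u+\ell^v}-t\|p\|_2^2$. Maximizing over $y\in\R$ shows that
$p_jy-e^y/2\le p_j\ln(2p_j)$. By $p_j\ge\kappa$ and \eqref{eq:kappa} we have
$\ln(2p_j)/p_j\le\ln(2\kappa)/\kappa\le\lambda$. Hence
$\ip p{\ell^u+\ell^v}\le\Phi/2+2\lambda\|p\|_2^2$. Finally,
$(t+2\lambda)\|p\|_2^2\le401tB$.
\end{proof}

\begin{lemma}\label{lem:output}
If the algorithm does not abort, then $x^\out\in p+V^\perp$ and $s^\out\in p+V$ are positive,
$x^\out s^\out\ge\kappa^2/4$, and $t\ip{x^\out}{s^\out}\le\Gamma+tB$.
\end{lemma}

\begin{proof}
Here $\tau=T$ and $\eta T=t$. The vector $s^\out$ is a convex combination of vectors in $p+V$.
Let $a=\eta\sum_k(x^{(k)}-p)$. Then $\ell^+=C^\top a$ and
$(t+\lambda)(x^\out-p)=(I-CS)^\top a$. This is orthogonal to $V$, because $I-CS$ vanishes on
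$V$.

As there was no abort, $\Phi\le2B$ and so $\ell\le\ln(2B)$. Since $\ell^-=-\ell^+$, we get
$\|\ell^+\|_\infty\le\ln(2B)$ and thus $\|S^\top\ell^+\|_\infty\le\sigma\ln(2B)$. By
\eqref{eq:kappa}, $\lambda p\ge3\sigma\ln(2B)\ge(1+\sigma)\ln(2B)+t/2$. Now \eqref{eq:sums}
yields
\[
(t+\lambda)x^\out\ge\frac\eta2\sum_k\big(1+u^{(k)}\big),\qquad
(t+\lambda)s^\out\ge\eta\sum_k\frac{\kappa^2}{1+u^{(k)}} .
\]
Both vectors are therefore positive. Applying Cauchy--Schwarz in each coordinate,
\[
x^\out s^\out\ge\frac{\kappa^2(\eta T)^2}{2(t+\lambda)^2}\ge\frac{\kappa^2}4 .
\]
By \eqref{eq:gap} we have $\ip{x^\out}{s^\out}=G(x^\out,s^\out)$. The function $G$ is affine,
$G(p,p)=\|p\|_2^2$, and $|S^\top\ell^+|\le\lambda p$. Therefore
\[
(t+\lambda)\ip{x^\out}{s^\out}=\Gamma+\lambda\|p\|_2^2-\ip p{S^\top\ell^+}
\le\Gamma+800\lambda B\le\Gamma+tB .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:success}]
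The algorithm has finitely many possible runs, and whether iteration $k$ takes place is decided
before it starts. We may thus sum Lemma~\ref{lem:potential} over $k<\tau$. The initial
potential is $m\le tB$, so
\begin{equation}\label{eq:summed}
\E\Big[\Phi+\Gamma+\frac\eta2\sum_{k<\tau}Q^{(k)}\Big]\le34tB .
\end{equation}
With Lemma~\ref{lem:lower} this gives $\E\sum_{k<\tau}\eta Q^{(k)}\le870tB\le B/1000$. The
first bound in \eqref{eq:totals} follows from $\|r\|_2^2\le Q$. The second follows from
Lemma~\ref{lem:change}(ii), because $28tB+\frac38\cdot B/1000\le B/1000$.

Let $Z=\Phi+\Gamma+tB$. By \eqref{eq:summed}, $\E Z\le35tB$. If the algorithm aborts, then
$\Phi\ge B/2$, and Lemma~\ref{lem:lower} gives $Z\ge B/4-400tB>100tB$. If it does not abort,
then $Z\ge t\ip{x^\out}{s^\out}\ge0$ by Lemma~\ref{lem:output}. So $Z$ is non-negative, and by
Markov's inequality $Z\le100tB$ with probability at least $0.65$. In this event there is no
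abort and $\ip{x^\out}{s^\out}\le100B$. Lemma~\ref{lem:output} provides the other requirements
of Task~\ref{task}.
\end{proof}

\subsection{Implementing the Long Step}\label{sec:time}

\begin{proof}[Proof of Lemma~\ref{lem:longstep}(a)]
Compute $P=M(M^\top M)^{-1}M^\top$ in $O(n^2d^{\omega-2})$ time, and run the exact variant with
$C=P$, $S=I$ and $\sigma=1$. Then $B=O(n\log^2n)$. By Proposition~\ref{prop:success} the output
solves Task~\ref{task}.

We store $\ell$, $\tilde\ell$ and the four vectors $Pp$, $Pu$, $Pv$, $Pz$. Initializing them
takes $O(n^2)$ time. Since $P^\top=P=P^2$,
\[
g=p+Pz-v,\qquad h=Pu-Pp,\qquad s=p+Pz+h,\qquad q=h-Pp-Pz+Pv .
\]
So an iteration takes $O(n)$ time, apart from refreshes. In line~\ref{line:refresh} we refresh
exactly the entries that violate \eqref{eq:lazy}. A refresh changes one entry of $u$, $v$ or
$z$. We then add a multiple of one column of $P$ to the stored product, in $O(n)$ time.

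When entry $i$ is refreshed, the iterations since its previous refresh (or since the start)
satisfy $\sum_k\eta\,\theta_i^{(k)}|\Delta_i^{(k)}|>1/2$, because $\theta_i$ was constant
during them. In the exact variant $\Delta=\bar\Delta$, so \eqref{eq:totals} shows that there
are at most $B/500$ refreshes. With $T=O(B)$, the loop takes $O(nB)=O(n^2\log^2n)$ time.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:longstep}(b)]
We describe an attempt that takes $\tilde O(nd+d^\omega)$ time, never returns a wrong answer,
and succeeds with probability at least $1/2$. Repeating it until it succeeds proves the claim.

\paragraph{The representation}
Draw $S_0$ from Lemma~\ref{lem:ose} and let $S=2S_0$. If this matrix has more than $n$ rows, use
$S=I$ instead. In both cases $N\le n$ and $N=\tilde O(d)$, and the columns of $S$ have
$\ell_1$-norm $\sigma$ for some $1\le\sigma=\tilde O(1)$. With probability at least $0.9$,
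\begin{equation}\label{eq:embed}
\|Sa\|_2\ge\|a\|_2\qquad\text{for all }a\in V .
\end{equation}
Assume this for now. Then $SM$ has rank $d$, and we compute
\[
F=\big((SM)^\top SM\big)^{-1}(SM)^\top\in\R^{d\times N}
\]
in $\tilde O(nd+d^\omega)$ time. We set $C=MF$, without forming this product. Its columns lie
in $V$, and $CSM=M$. As $SMF$ is an orthogonal projection, \eqref{eq:embed} gives
$\|Ca\|_2\le\|SMFa\|_2\le\|a\|_2$ for all $a\in\R^N$. So $(C,S)$ is a $\sigma$-representation,
and $B=\tilde O(n)$. We run the sampled variant, at first with the idealized data-structures.

\paragraph{Sampling the residual}
We store $\tilde w$, the number $\|\tilde w\|_1$, and the $d$-dimensional vectors $\zeta=Fz$
and $\xi=M^\top(u-p)$. A refresh updates these in $O(d)$ time. We have
\[
r=\begin{pmatrix}g\\h\end{pmatrix}
=\begin{pmatrix}M&0&p-v\\0&F^\top&0\end{pmatrix}
\begin{pmatrix}\zeta\\\xi\\1\end{pmatrix}.
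\]
We keep this matrix in an instance of Lemma~\ref{lem:sampler}. A refresh changes at most one of
its rows. Calling \textsc{Sample} on $\sqrt\eta\,(\zeta,\xi,1)$ selects each $i$ independently
with probability $\pi_i$. For each selected $i$ we compute $r_i$ and $\hat r_i$ in $O(d)$ time.
By \eqref{eq:totals}, the expected total number of selected indices is at most $B$, and all
calls together take $\tilde O(d(T+B))=\tilde O(nd)$ expected time.

\paragraph{Maintaining the lazy copy}
After $k$ iterations we store the $d$-dimensional vectors
\[
Y=\eta\sum_{k'<k}\big(\zeta^{(k')}+F\hat h^{(k')}\big),\qquad
\Xi=\eta\sum_{k'<k}\big(\xi^{(k')}-M^\top\hat g^{(k')}\big).
\]
Updating them costs $O(d)$ per iteration and $O(d)$ per selected index. In terms of them,
\[
\ell^u=\eta\sum_{k'<k}\big(f^{(k')}-p\big)-MY,\qquad
\ell^v=\eta\sum_{k'<k}\big(\hat g^{(k')}-\tfrac12u^{(k')}\big),\qquad
\ell^\pm=\pm F^\top\Xi .
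\]
The $i$th entry of each of the two sums is an affine function of $k$, as long as $u_i$ is not
refreshed and $\hat g_i=0$. Otherwise its two coefficients can be updated in constant time.
Hence $\ell=H^{(k)}(Y,\Xi,k,1)$ for a matrix $H^{(k)}\in\R^{m\times(2d+2)}$, in which each
refresh changes at most two rows and each selected index at most one.

We implement line~\ref{line:refresh} by Lemma~\ref{lem:tracker}, with
$\alpha^{(k)}=\eta\bar\Delta^{(k)}$ and $\beta^{(k)}=\eta(\Delta^{(k)}-\bar\Delta^{(k)})$. By
Lemma~\ref{lem:change}(i) and \eqref{eq:basic},
$\E_k\|\theta^{(k)}\beta^{(k)}\|_2^2\le2\eta B$. Together with \eqref{eq:totals}, this allows
$\Lambda=B/1000+2tB\le B$. So the expected number of refreshes is $\tilde O(n)$. It follows that
also $U=\tilde O(n)$, and the whole loop takes $\tilde O(nd)$ expected time.

\paragraph{The output}
We have $s^\out=p+MY/(t+\lambda)$. By \eqref{eq:sums}, $x^\out$ is determined by $\ell^v$,
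$\ell^+$ and $\sum_ku^{(k)}$. The last sum can be accumulated in constant time per refresh, plus
$O(n)$ time at the end. So the output takes $\tilde O(nd)$ further time.

\paragraph{Removing the assumptions}
An attempt uses the actual data-structures, with total failure probability at most $0.01$. They
perform polynomially many operations in $n$, so the factors hidden in Section~\ref{sec:ds} are
$\polylog(n)$. We give up if an operation is undefined, for example because $SM$ does not have
rank $d$. We also give up once the running time exceeds $20$ times the above bound on its
expectation. Finally we test the output. The condition $s^\out\in p+V$ holds by construction.
The equation $M^\top(x^\out-p)=0$ and the inequalities of Task~\ref{task} can be checked in
$O(nd)$ time. Thus no wrong answer is returned, even if \eqref{eq:embed} fails. By
Proposition~\ref{prop:success} and Markov's inequality for the running time, an attempt succeeds
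with probability at least $0.9\,(0.65-0.05-0.01)>1/2$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:det} and~\ref{thm:rand}]
Lemma~\ref{lem:init} gives a linear program with $n+2$ variables and $d+1$ linearly independent
constraints, together with a $\frac12$-centered pair. Let $\gamma=\delta/(n+3)$. We apply
Lemma~\ref{lem:longstep} to this program until $400(n+2)\mu\le\gamma^2$. The final pair has
duality gap at most $\gamma^2$, so Lemma~\ref{lem:init} turns it into a vector satisfying
\eqref{eq:guarantee}. Each application divides $\mu$ by four, so there are $O(\log(n/\delta))$
of them. Part (a) of Lemma~\ref{lem:longstep} now gives Theorem~\ref{thm:det}, and part (b)
gives Theorem~\ref{thm:rand}.
\end{proof}

\section{Open Problems}

Our deterministic algorithm writes down an $n\times n$ matrix, so it is not competitive when
$d$ is very small. Is there a deterministic solver with running time
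$\tilde O(nd^{\omega-1}\log(n/\delta))$? Our randomized algorithm spends $\tilde O(d)$ time per
refresh even if $A$ is sparse. Can the term $nd$ be replaced by $\mathrm{nnz}(A)$? Finally, we
have only counted arithmetic operations. Since no inverse is ever updated, the method may also
be a useful starting point for bounds on the bit complexity.

\appendix

\section{Appendix}

The following initialization is the one of \cite{YTM94,CLS19}, which is also used in
\cite{Bra20}. We prove the version that we need.

\begin{lemma}\label{lem:init}
Under the assumptions of Theorem~\ref{thm:det}, let $\gamma=\delta/(n+3)$ and
$c'=c/\|c\|_\infty$, with $c'=0$ if $c=0$. Let $\mathbf 1\in\R^n$ be the all-ones vector, and
consider the linear program given by
\[
\bar A=\begin{pmatrix}A&0&b/R-A\mathbf 1\\\mathbf 1^\top&1&0\end{pmatrix},\qquad
\bar b=(b/R,\ n+1),\qquad\bar c=(\gamma c',\ 0,\ 1).
\]
Then $\bar A$ has rank $d+1$, and the pair $\bar x=(\mathbf 1,1,1)$,
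$\bar s=(\mathbf 1+\gamma c',1,1)$ is $\frac12$-centered. If $(\bar x,\bar s)$ is any feasible
pair with $\ip{\bar x}{\bar s}\le\gamma^2$, and $x'$ consists of the first $n$ entries of
$\bar x$, then $x=Rx'$ is non-negative and satisfies \eqref{eq:guarantee}.
\end{lemma}

\begin{proof}
The first $n+1$ columns of $\bar A$ already have rank $d+1$. The given pair satisfies
$\bar A\bar x=\bar b$ and $\bar s=\bar c-\bar A^\top(0,\dots,0,-1)$. Since $\gamma\le1/4$, all
products $\bar x_i\bar s_i$ lie in $[3/4,5/4]$, so the pair is $\frac12$-centered.

Now let $(\bar x,\bar s)$ be feasible with gap at most $\gamma^2$, and let $\vartheta\ge0$ be
the last entry of $\bar x$. If $x^*$ is optimal for the original program, then
$(x^*/R,\ n+1-\|x^*\|_1/R,\ 0)$ is feasible for the new one. By weak duality,
\[
\gamma\ip{c'}{x'}+\vartheta\le\gamma\ip{c'}{x^*}/R+\gamma^2 .
\]
Dropping $\vartheta$ gives $c^\top x\le\mathrm{OPT}+\gamma\|c\|_\infty R$. Using
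$\|x^*\|_1\le R$ and $\|x'\|_1\le n+1$, the same inequality gives
$\vartheta\le\gamma+\gamma^2+\gamma(n+1)\le\delta$. The first $d$ constraints say that
$Ax-b=\vartheta(RA\mathbf 1-b)$, and the second bound in \eqref{eq:guarantee} follows.
\end{proof}

\end{document}
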